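\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}
\nc{\BC}{{\mathbb C}}
\nc{\BR}{{\mathbb R}}
\nc{\BZ}{{\mathbb Z}}
\nc{\BG}{{\mathbb G}}
\nc{\BP}{{\mathbb P}}
\nc{\CD}{{\mathcal D}}
\nc{\CE}{{\mathcal E}}
\nc{\CG}{{\mathcal G}}
\nc{\CL}{{\mathcal L}}
\nc{\CN}{{\mathcal N}}
\nc{\CP}{{\mathcal P}}
\nc{\CS}{{\mathcal S}}
\nc{\CV}{{\mathcal V}}
\nc{\fg}{{\mathfrak g}}
\nc{\fb}{{\mathfrak b}}
\nc{\fn}{{\mathfrak n}}
\nc{\ft}{{\mathfrak t}}
\nc{\fri}{{\mathfrak i}}
\nc{\bS}{{\mathbf S}}
\nc{\Bun}{\on{Bun}}
\nc{\Op}{\on{Op}}
\nc{\Loc}{\on{Loc}}
\nc{\Conn}{\on{Conn}}
\nc{\ord}{\on{ord}}
\nc{\ad}{\on{ad}}
\nc{\eps}{\varepsilon}

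\title{Relation between opers with unitary monodromy and Zastava spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{The two numbers}

\ssec{Introduction}

Braverman, Gaitsgory and Vybornov \cite{BGV} compare two sets of cycles that
count a tensor product multiplicity for $GL_n$. One consists of components of
a Springer fiber, the other of Mirkovi\'c--Vilonen cycles, and the comparison
takes place on a Zastava space. Tensor product multiplicities also count
something of a different nature: opers on $\BP^1$ with prescribed integral
exponents and trivial monodromy, cf.\ \cite{Ry}.

Unlike the cycles, opers make sense for {\it real} exponents. The condition that
then takes the place of trivial monodromy is that the monodromy be unitary.
For $SL_2$, an oper with unitary monodromy is a metric of constant positive
curvature with prescribed cone angles. For a general group it gives a solution
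of the Toda system with singular sources. One would like to know when such
opers exist, and how many there are.

In rank one, Chen and Lin \cite{CL} computed the topological degree of the
corresponding equation. The results in higher rank that we know of are
partial. For groups of rank two there are a priori estimates \cite{LWYZ},
degree computations in restricted ranges of the parameters \cite{LLWY},
variational existence theorems \cite{BJMR}, and a count on flat tori \cite{ChL}.

In this paper we compute the signed number of opers with unitary monodromy
for every simple group, every curve and all generic real exponents. The
answer, Theorem~\ref{main}, extends Steinberg's formula for tensor product
multiplicities to real weights and arbitrary genus.\footnote{Our number is a
finite-dimensional intersection number. We do not prove that it equals the
Leray--Schauder degree of the Toda system. Nor do we claim that there are no
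solutions when it vanishes.}

\medskip

The argument has three steps. We first present unitary opers as the zeros of a
$1$-form on a variety $U$ of stable parabolic bundles equipped with a
reduction to the maximal unipotent subgroup. We then show that no zeros are
lost at infinity, so that their number is, up to sign, the Euler
characteristic of $U$. Finally, we unfold this Euler characteristic into a
sum over Zastava spaces, where it factorizes over the points of the curve.

Several of the ideas are borrowed. The relation between Whittaker
coefficients and intersections with the Kostant section appears in
\cite{FR, NT}. Counting critical points by logarithmic forms is as in
\cite{Si}. The last step combines the inversion of the Harder--Narasimhan
recursion \cite{LR} with the classical computation of the Whittaker
coefficient of an Eisenstein series, in the geometric form of \cite{FGV}.

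\ssec{Conventions}

We work over $\BC$, and $\chi$ denotes the Euler characteristic with compact
supports. Let $G$ be a simple, simply connected group of rank $r$, with a
maximal compact subgroup $K$, opposite Borel subgroups $B=TN$ and $B^-$, Weyl
group $W$ with sign character $\epsilon$, and positive roots $\Phi^+$. We write
$\alpha_k$ for the simple roots, $\check\alpha$ for the coroots, and $V_k$ for
the fundamental representations, with highest weights $\varpi_k$ and highest
vectors $v_k$. The half-sum of the positive {\it coroots} is $\rho$, and
$w\cdot\lambda=w(\lambda+\rho)-\rho$. Simple root vectors are normalized by
$(e_k,f_k)=1$ for the Killing form, and $f=\sum f_k$. An element
$\gamma\in\ft_\BR$ is called {\it positive} if $\varpi_k(\gamma)>0$ for all $k$.

Let $X$ be a smooth connected projective curve of genus $g$, and
$S=\{x_1,...,x_m\}$ a non-empty set of points, with
$$s:=2g-2+m>0.$$
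We fix a local coordinate $z$ at each $x_i$, and a square root of the canonical
bundle $\Omega$. The latter defines a $T$-bundle $\Omega^\rho$.

Let $\lambda=(\lambda_1,...,\lambda_m)$ be elements of $\ft_\BR$ with
$\alpha_k(\lambda_i)>-1$ for all $k,i$. Set
$$\mu_i=\lambda_i+\rho,\qquad h=\textstyle\sum_i\lambda_i-(2g-2)\rho.$$
We will use two genericity conditions:

\smallskip

\noindent (A) $\alpha(\lambda_i)\notin\BZ$ for all roots $\alpha$ and all $i$.

\smallskip

\noindent (B) $\varpi_k(w_1\lambda_1+...+w_m\lambda_m)\notin\BZ$ for all $k$ and
all $w_1,...,w_m\in W$.

\smallskip

Under (B), a $G$-local system on $X-S$ with local monodromies conjugate to
$\exp(2\pi i\lambda_i)$ has no reduction to a maximal parabolic. Indeed, apply
the character $\varpi_k$ of this parabolic to the relation in $\pi_1(X-S)$.

\ssec{Opers} \label{opers}

An {\it $N$-structure} on a $G$-bundle $E$ is a reduction to $B$, together with
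an identification of the induced $T$-bundle with $\Omega^\rho$. It amounts to
a collection of nowhere vanishing sections $\kappa_k$ of
$V_k(E)\otimes\Omega^{-\varpi_k(\rho)}$ that satisfy the Pl\"ucker relations.
An {\it $N$-frame} is a local section of the $B$-bundle lying over $(dz)^\rho$.

An {\it oper} on $X-S$ is a bundle with an $N$-structure and an algebraic
connection whose matrix in $N$-frames lies in $(f+\fb)dz$. It has {\it exponent}
$\lambda_i$ at $x_i$ if, in some meromorphic $N$-frame multiplied by
$z^{-\rho}$, the connection is
\begin{equation} \label{log form}
d+(f-\mu_i+b(z))\frac{dz}{z},\qquad b\in z\fb[[z]].
\end{equation}
By the Drinfeld--Sokolov normal form \cite{BD}, opers with regular
singularities form a finite-dimensional affine space. Those with exponents
$\lambda$ form an affine subspace $\Op_\lambda$ of dimension
$$d=(g-1)\dim G+m|\Phi^+|.$$

We call an oper {\it unitary} if its monodromy is conjugate into $K$. In this
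case $V_k(E)$ has a flat Hermitian norm. Since the local monodromy is semisimple,
\eqref{log form} is taken to $d-\mu_i\,dz/z$ by a holomorphic gauge
transformation whose value at $0$ lies in $B^-$. As $\mu_i$ is dominant, we
obtain that near $x_i$
\begin{equation} \label{growth}
\log|\kappa_k|=-\varpi_k(\lambda_i)\log|z|+O(1).
\end{equation}
Set $e^{u_k}=\partial_z\partial_{\bar z}\log|\kappa_k|^2$. The vector
$v_k\wedge f_kv_k$ is a highest vector of weight $2\varpi_k-\alpha_k$, so
$e^{u_k}$ is a constant multiple of
$\prod_j|\kappa_j|^{-2\alpha_k(\check\alpha_j)}$. Thus the conformal metrics
$e^{u_k}|dz|^2$ solve the Toda system
\begin{equation} \label{Toda}
\partial_z\partial_{\bar z}u_k+\sum_j\alpha_k(\check\alpha_j)e^{u_j}=0,\qquad
u_k=2\alpha_k(\lambda_i)\log|z|+O(1)\text{ at }x_i.
\end{equation}
Their cone angles are $2\pi\alpha_k(\mu_i)$. The area of the $k$-th metric is a
positive multiple of $\varpi_k(h)$, so unitary opers can exist only if $h$ is
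positive.

\ssec{Parabolic bundles} \label{parabolic}

For $\gamma\in\ft_\BR$, let $I_\gamma\subset G((z))$ be the parahoric subgroup
whose Lie algebra is spanned by $\ft[[z]]$ and the $z^ne_\alpha$ with
$n\geq\alpha(\gamma)$. Let $\fri^+_\gamma$ be the Lie algebra of its
pro-unipotent radical. On the space $V((z))$, for a representation $V$, the
group $I_\gamma$ preserves the function
$$\ord_\gamma\Big(\sum z^nv_{n,\nu}\Big)=\min\{n-\nu(\gamma)\,:\,v_{n,\nu}\neq0\},$$
where $v_{n,\nu}$ has weight $\nu$.

Assume (A) and (B). Then each $I_{\lambda_i}$ is an Iwahori subgroup. Let $\CG$
be the group scheme that equals $G$ away from $S$ and is given by
$I_{\lambda_i}$ at $x_i$, and let $\Bun$ be the stack of $\CG$-torsors.

A generic reduction of $E\in\Bun$ to the $k$-th maximal parabolic defines a
line in the generic fiber of $V_k(E)$. Its {\it degree} is the sum of the
orders of a rational section of this line, where we use $\ord_{\lambda_i}$ at
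$x_i$ and $\ord_0$ elsewhere. By (B), the degree is never zero. The torsor is
{\it stable} if all such degrees are negative.

A connection on $E|_{X-S}$ is {\it admissible} if its matrix at each $x_i$ lies
in $(-\lambda_i+\fri^+_{\lambda_i})dz/z$. By successive approximation, such a
connection is locally $I_{\lambda_i}$-equivalent to $d-\lambda_i\,dz/z$. By
(A), the group of automorphisms of the latter in $G((z))$ is $T$. Hence a
connection on $X-S$ has at most one admissible extension, and torsors with an
admissible connection form the stack $\Loc_\lambda$ of local systems with local
monodromies $\exp(2\pi i\lambda_i)$.

We will use the theorem of Mehta and Seshadri \cite{MS}, in the form proved for
general $G$ in \cite{TW}. It says that stable torsors form a smooth proper
Deligne--Mumford stack $M$ of dimension $d$ (possibly empty), and that forgetting
the connection is a homeomorphism from the unitary locus
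$\Loc^K_\lambda\subset\Loc_\lambda$ onto $M$.

Thus the open substack $\Conn\subset\Loc_\lambda$ lying over $M$ is a
$T^*M$-torsor, and $\Loc^K_\lambda$ is the image of a continuous section
$\sigma:M\to\Conn$.

\ssec{}

We can now define the two numbers. Let $\Op^{st}_\lambda\subset\Op_\lambda$ be
the preimage of $\Conn$. On this $d$-dimensional manifold, $\nabla-\sigma(E)$ is
a section of the rank $d$ bundle $T^*M$, and its zeros are the unitary opers.
By Proposition~\ref{compact} below they form a compact set. We let
$\iota(\lambda)$ be the Euler number of this section. In other words,
$\iota(\lambda)$ is the intersection number of $\Op_\lambda$ with
$\Loc^K_\lambda$.

For $\gamma\in\ft_\BR$, let $\CP(\gamma)$ be the number of families of
non-negative integers $n_{\alpha,j}$, with $\alpha\in\Phi^+$ and $1\leq j\leq s$,
such that $\gamma-\sum n_{\alpha,j}\check\alpha$ is positive. Set
\begin{equation} \label{Steinberg}
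c(\lambda)=\sum_{w_1,...,w_m\in W}\epsilon(w_1\cdots w_m)\,
\CP(w_1\mu_1+...+w_m\mu_m-s\rho).
\end{equation}
Equivalently, $c(\lambda)$ is the sum of the coefficients of $e^\gamma$, over
all positive $\gamma$, in
\begin{equation} \label{series}
e^{(2-2g)\rho}\prod_{\alpha\in\Phi^+}(1-e^{-\check\alpha})^{-s}\cdot
\prod_{i=1}^m\ \sum_{w\in W}\epsilon(w)e^{w\cdot\lambda_i}.
\end{equation}
This number is locally constant on the set where (B) holds. Finally, set
$$n(\lambda)=-r+\sum_{\alpha\in\Phi^+}\Big(g-1-(2g-2)\alpha(\rho)+
\sum_i\lceil\alpha(\lambda_i)\rceil\Big).$$

\begin{thm} \label{main}
If $\lambda$ satisfies {\em (A)} and {\em (B)}, then
$\iota(\lambda)=(-1)^{n(\lambda)}c(\lambda)$.

If $\lambda$ satisfies {\em (B)} and $c(\lambda)\neq0$, then there is a unitary
oper with exponents $\lambda$, and the system \eqref{Toda} has a solution.
\end{thm}

Below, $V^\nu$ denotes the irreducible representation of the Langlands dual Lie
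algebra $\check\fg$ with highest weight $\nu$.

\begin{cor} \label{examples} \hfill

\smallskip

\noindent{\em (a)} Let $g\geq1$, and let all $\lambda_i$ be strictly dominant.
Then $c(t\lambda)\sim C\,t^{s|\Phi^+|}$ as $t\to\infty$, with $C>0$. In
particular, unitary opers with exponents $t\lambda$ exist for all large $t$ such
that $t\lambda$ satisfies {\em (B)}.

\smallskip

\noindent{\em (b)} Let $g\geq 1$ and $G=SL_n$. Let the $\lambda_i$ be dominant
integral coweights whose sum generates the quotient of the coweight lattice by
the coroot lattice. Then a unitary oper exists if and only if $h$ is positive.
For $g=1$ we have $c(\lambda)=\frac1n\prod_i\dim V^{\lambda_i}$.

\smallskip

\noindent{\em (c)} Let $g=0$, and let $\nu_i$ be dominant integral coweights
whose sum lies in the coroot lattice. If $\delta>0$ is small and each $\mu_i$ is
sufficiently close to $(1+\delta)(\nu_i+\rho)$, then
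$$c(\lambda)=(-1)^{|\Phi^+|}\dim\,(V^{\nu_1}\otimes...\otimes V^{\nu_m})^{\check\fg}.$$
\end{cor}

In type $A$, part (c) includes the multiplicity spaces studied in \cite{BGV}.

\section{The construction}

\ssec{}

We begin with the compactness statement used above. It does not require (A).

\begin{prop} \label{compact}
Let $\lambda^{(n)}\to\lambda$, where $\lambda$ satisfies {\em (B)}. Then every
sequence of unitary opers $\nabla_n\in\Op_{\lambda^{(n)}}$ has a subsequence
that converges to a unitary oper in $\Op_\lambda$.
\end{prop}

\begin{proof}
Choose flat frames on the universal cover of $X-S$ in which the monodromy of
$\nabla_n$ lies in $K$. We may assume that these monodromies converge to a
homomorphism $\varrho$. Fix a smooth metric on $\Omega$, and positive smooth
functions $r_i$ on $X-x_i$ equal to $|z|$ near $x_i$. By \eqref{growth}, the
function
$$\phi_{k,n}=\log|\kappa_{k,n}|+\textstyle\sum_i\varpi_k(\lambda^{(n)}_i)\log r_i$$
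is bounded. Since $\kappa_{k,n}$ is holomorphic, the Laplacian of $\phi_{k,n}$
on $X$ is bounded from below uniformly in $n$. Hence the functions
$\phi_{k,n}-\sup\phi_{k,n}$ are bounded in $L^1$.

Define $t_n\in T$ by $\varpi_k(t_n)=\exp(\sup\phi_{k,n})$. Along a subsequence,
the sections $\varpi_k(t_n)^{-1}\kappa_{k,n}$ converge to non-zero
$\varrho$-equivariant holomorphic sections $\kappa_k$. On a disc where none of
the $\kappa_k$ vanishes, we can choose convergent $N$-frames for these rescaled
sections. In these frames $\nabla_n$ is congruent to
$\sum_k\alpha_k(t_n)^{-1}f_k\,dz$ modulo $\fb$, so the numbers
$\alpha_k(t_n)^{-1}$ converge.

If one of the limits were zero, the line spanned by $\kappa_k$ would be
constant. Then $\varrho$ would take values in a parabolic, contrary to (B). So
$t_n$ converges, and the opers $\nabla_n$ converge on the disc. In
Drinfeld--Sokolov coordinates, restriction to the disc is an injective affine
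map on a finite-dimensional space. Therefore they converge globally, and the
limit has monodromy $\varrho$.
\end{proof}

It follows that $\iota(\lambda)$ is locally constant on the set where (A) and
(B) hold. From now on we assume both conditions, unless stated otherwise.

\ssec{} \label{N}

Let $\CN$ be the stack of torsors under the closure of $N$ in $\CG$, twisted by
$\Omega^\rho$. This group scheme is a successive extension of the line bundles
$$\CL_\alpha=\Omega^{\alpha(\rho)}\big(-\textstyle\sum_i
\lceil\alpha(\lambda_i)\rceil x_i\big),\qquad\alpha\in\Phi^+.$$
Adding a level structure along a large divisor, we can write $\CN$ as the
quotient of an affine space $A$ by a unipotent group. In particular, invertible
functions on $\CN$ are constant. The torus $T$ acts on $\CN$, and the natural
map $\pi:\CN\to\Bun$ is $T$-invariant.

Since $\alpha_k(\lambda_i)>-1$, we have $\CL_{\alpha_k}\subset\Omega$. This
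defines functions
$$\psi_k:\CN\to H^1(X,\CL_{\alpha_k})\to H^1(X,\Omega)=\BC,\qquad
\psi=\textstyle\sum_k\psi_k.$$
Explicitly, trivialize a point of $\CN$ on $X-S$, so that it is given by gluing
data $n_i\in N((z))$. Then $\psi_k$ is the sum of the residues of their
$e_k$-components.

Let $\CN^{st}=\pi^{-1}(M)$. Its points have automorphism groups that are both
finite and unipotent, so it is a smooth algebraic space. Write
$h=\sum_kp_k[e_k,f_k]$. By (B), all $p_k$ are non-zero. We set
$$U=\{a\in\CN^{st}\,:\,\psi_k(a)=p_k\text{ for all }k\}.$$
It is smooth of dimension $n(\lambda)$. Up to translation by $T$, it does not
change when $\lambda$ is moved slightly.

Let $a\in\CN$, and let $\nabla$ be an admissible connection on $\pi(a)$, with
matrices $A_i$ at the points $x_i$. Its reduction modulo $\fb$ is, by Serre
duality, a covector $\eta(a,\nabla)\in T^*_a\CN$. On the tangent vector given by
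$\xi_i\in\fn((z))$, it takes the value $\sum_i\on{Res}(A_i,\xi_i)$. Under the
same duality, $d\psi_k$ corresponds to $f_k\,dz$.

\begin{lem} \label{zero scheme}
The zero scheme of the section $\eta|_{TU}$ of $T^*U$ over $U\times_M\Conn$ is
isomorphic to $\Op^{st}_\lambda$.
\end{lem}

\begin{proof}
The following argument applies over any Artinian base. Suppose that
$\eta(a,\nabla)=\sum c_k\,d\psi_k$. In a trivialization of $a$ on $X-S$, the
$\ft$-component of $\nabla$ is a connection on $\Omega^\rho$, so its residues add
up to $-(2g-2)\rho$. Passing to the frames at the $x_i$ subtracts
$\sum c_k\psi_k(a)[e_k,f_k]$ from this sum, and the result is $-\sum\lambda_i$.
Hence
$$c_k\psi_k(a)=p_k.$$
So the conditions $a\in U$ and $\eta|_{TU}=0$ are together equivalent to
$a\in\CN^{st}$ and $\eta=d\psi$.

A pair $(a,\nabla)$ with $\eta=d\psi$ restricts to an oper on $X-S$.
Admissibility says that it has the form \eqref{log form} with
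$b\in\fri^+_{\mu_i}$. Conversely, take any connection of the form
\eqref{log form}. The operator $n+\ad(f-\mu_i):\fn\to\fb/\ft$ is triangular,
with diagonal entries $n-\alpha(\mu_i)\neq0$. Therefore, order by order in $z$, we
can change the $N$-frame so that $b\in z\ft[[z]]$. This gives an admissible
extension, which is unique by Sect.~\ref{parabolic}.
\end{proof}

Let $\theta$ be the continuous section of $T^*U$ given by
$\theta(a)=\eta(a,\sigma(\pi(a)))|_{TU}$.

\begin{prop} \label{Euler number}
The Euler number of $\theta$ equals $\iota(\lambda)$.
\end{prop}

\begin{proof}
Consider the section $(\eta|_{TU},\nabla-\sigma)$ of $T^*U\oplus T^*M$ over
$U\times_M\Conn$. Its second component cuts out a copy of $U$, on which the first
becomes $\theta$. By Lemma~\ref{zero scheme}, the zero scheme of the first
component is smooth of the expected dimension $d$, so this component is
transversal to zero. On its zero scheme, the second component is the section that
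defines $\iota(\lambda)$.
\end{proof}

The next section is devoted to the proof of the following result.

\begin{thm} \label{Euler} \hfill

\smallskip

\noindent{\em (a)} The Euler number of $\theta$ equals $(-1)^{\dim U}\chi(U)$.

\smallskip

\noindent{\em (b)} $\chi(U)=c(\lambda)$.
\end{thm}

\ssec{}

Let us deduce the statements of Sect.~1. The first assertion of
Theorem~\ref{main} follows from Proposition~\ref{Euler number} and
Theorem~\ref{Euler}. For the second, approximate $\lambda$ by exponents that
satisfy (A) and (B) and have the same value of $c$, and apply
Proposition~\ref{compact}.

For Corollary~\ref{examples}(a), let $H$ be the image of the Lebesgue measure on
$\BR_{\geq0}^{\Phi^+}$ under $(y_\alpha)\mapsto-\sum y_\alpha\check\alpha$. Each
term of \eqref{Steinberg} counts lattice points in a polytope in
$\BR^{s|\Phi^+|}$. Hence $t^{-s|\Phi^+|}c(t\lambda)$ tends to the measure of the
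positive cone with respect to
$$H^{*(2g-2)}*H_1*...*H_m,\qquad
H_i=\textstyle\sum_w\epsilon(w)\,\delta_{w\lambda_i}*H.$$
Here $H_i$ is the Duistermaat--Heckman measure of a regular coadjoint orbit. It is
positive, and its support is the convex hull of $W\lambda_i$. So the convolution
is a positive measure, and its support contains the positive element
$\sum\lambda_i$. This gives $C>0$.

Let $D=e^\rho\prod(1-e^{-\check\alpha})$. For dominant integral exponents,
\eqref{series} equals $D^{2-2g}\prod\on{ch}V^{\lambda_i}$. In the situation of
(b), condition (B) holds, and this series has non-negative coefficients and
leading term $e^h$. This proves the criterion. If $g=1$, exactly one of the $n$
cyclic permutations of each weight is positive, because its partial sums are
pairwise distinct. This gives the value of $c(\lambda)$.

For (c), let $y=\sum w_i(\nu_i+\rho)$ and $\beta=\sum n_{\alpha,j}\check\alpha$. If
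$y-s\rho-\beta$ lies in the closure of the positive cone, then $y$ is positive.
So, for small $\delta$, this condition is equivalent to the positivity of
$(1+\delta)y-s\rho-\beta$. Hence $c(\lambda)$ is the constant term of the Laurent
polynomial
$$D^2\textstyle\prod_i\on{ch}V^{\nu_i}\big/\prod_k(1-e^{-\check\alpha_k}).$$
Average it over $W$, using the identity
$\sum_w\prod_k(1-e^{-w\check\alpha_k})^{-1}=1$, and apply Weyl's integration
formula.

\section{Proof of Theorem~\ref{Euler} and Zastava spaces}

\ssec{}

To prove part (a), we need to know how $\theta$ behaves at infinity. Let
$\CD=\det R\Gamma(X,\ad E)$ be the determinant line bundle on $\Bun$. Let
$\CS\to\Bun$ be the product of the corresponding $\BG_m$-torsor and of the $m$
torsors defined by the homomorphisms $I_{\lambda_i}\to T$. Its structure group
is the torus $\bS=\BG_m\times T^m$.

Over $\CN$ the $T$-torsors are trivial. Moreover, $\ad E$ is filtered with constant
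line bundles as subquotients, which trivializes $\CD$. We obtain a lift
$\wt\pi:\CN\to\CS$ of $\pi$.

\begin{lem} \label{twisted}
The stack $\Conn$ identifies with that of $\bS$-invariant fields of covectors on
the fibers of $\CS|_M$, whose restriction to the vertical directions is
$$\ell(\lambda)=\ell_0-(0,\lambda_1,...,\lambda_m)\in\on{Lie}(\bS)^*.$$
Here $\ell_0$ is locally constant in $\lambda$, and its first component is
non-zero. Under this identification, $\eta(a,\nabla)=\wt\pi^*\nabla$.
\end{lem}

\begin{proof}
Consider torsors trivialized on the formal discs around $S$. The Lie algebra
$\oplus_i\,\fg((z))$ acts transitively on their moduli space, and its Kac--Moody
extension acts on $\CD$ at a non-zero level. We use the standard description of the
twisted cotangent bundle, cf.\ \cite{BF}: covectors on $\CD^\times$ that take a
certain non-zero value on the Euler field correspond to connections on
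$E|_{X-S}$, and the value of such a covector on $(\xi_i)$ is
$\sum\on{Res}(A_i,\xi_i)$.

A connection is admissible if and only if this functional vanishes on each
$\fri^+_{\lambda_i}$ and equals $-\lambda_i$ on the $i$-th copy of $\ft$. This gives
the first assertion; the other components of $\ell_0$ account for the splitting of
the central extension over $I_{\lambda_i}$. The trivialization of $\CD$ over $\CN$ is
invariant under the groups $N((z))$, because it is unique up to a scalar and these
groups have no characters. This gives the formula for $\eta$.
\end{proof}

\ssec{}

Since $M$ is of finite type and the $\kappa_k$ have bounded poles along $S$, we can
choose a finite set $Y\subset X-S$ such that, for every $E\in M$, sections with
these bounds are determined by their values on $Y$. Thus $\kappa_k$ becomes a
nowhere vanishing section over $\CN^{st}$ of a vector bundle $\CV_k$ on $M$, with
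fibers $\oplus_{y\in Y}V_k(E)_y$. The resulting map from $U$ to the total space of
$\oplus\CV_k$ is separated and quasi-finite.

By Zariski's main theorem and resolution of singularities, there is a smooth
proper Deligne--Mumford stack $\ol U$ over $M$, containing $U$ as the complement of
a normal crossing divisor, such that the maps $U\to\BP(\CV_k)$ extend to $\ol U$.
To a boundary component $\Delta$ we attach two cocharacters. The first, $o_\Delta$,
is the order of $\wt\pi$ along $\Delta$; it is a cocharacter of $\bS$. The second,
$v_\Delta$, is the cocharacter of $T$ such that $\varpi_k(v_\Delta)$ is the order of
$\kappa_k$ along $\Delta$.

By Lemma~\ref{twisted}, $\theta$ extends to a continuous section of the logarithmic
cotangent bundle of $\ol U$, with constant residue
$\langle\ell(\lambda),o_\Delta\rangle$ along $\Delta$. Both sides of (a) are locally
constant in $\lambda$, so we may move $\lambda$ and assume that
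\begin{equation} \label{generic}
\langle\ell(\lambda),o_\Delta\rangle\neq0\quad\text{whenever}\quad o_\Delta\neq0.
\end{equation}
The other components are controlled by the next lemma. The role of the determinant
bundle in it is the same as in the description of the boundary of Zastava spaces in
\cite{BFG}.

\begin{lem} \label{null}
If $o_\Delta=0$, then $\varpi_k(v_\Delta)\leq0$ for all $k$, and $v_\Delta\neq0$.
\end{lem}

\begin{proof}
Let $R=\BC[[\tau]]$, and take an arc $\on{Spec}R\to\ol U$ transversal to $\Delta$ at
a general point. It gives a torsor $\CE$ on $X\times\on{Spec}R$ whose generic fiber
comes from $U$. Trivialize $\CE$ on the formal disc at $x_i$. The generic
$N$-frame is then given by an element $n_-\,t(z)\,n_+$ of $I_{\lambda_i}$ with
coefficients in $\BC((\tau))$, written in its Iwahori factorization. Since
$o_\Delta=0$, we have $t(0)\in T(R)$. The component of $\kappa_k$ along $v_k$ is
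$\varpi_k(t(z))$. Hence $\varpi_k(v_\Delta)\leq0$.

Suppose that $v_\Delta=0$. Then all $\kappa_k$ have coefficients in $R$, and so do
$t(z)^{\pm1}$ and $n_-$. Thus the reduction extends over $R$ near $S$. It also
extends over the rest of $X\times\on{Spec}R$, outside the finite set $Z$ of zeros of
the $\kappa_k$.

Extend the filtration of $\ad\CE$ across $Z$ by saturated subsheaves. Its
subquotients are the constant line bundles, tensored with ideals of finite
colength. The first component of $o_\Delta$ is, up to sign, the sum of these
colengths. So the ideals are trivial, and the reduction to $B$ extends across $Z$.
Then each $\kappa_k$ is a section of a line bundle that vanishes at most in
codimension two, whence $Z=\emptyset$. This means that the whole arc lies in $U$,
which is a contradiction.
\end{proof}

Choose smooth Hermitian metrics on the bundles $\CV_k$ over $M$, and set
$$\phi=\textstyle\sum_k\log\|\kappa_k\|^2,\qquad
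\theta_\eps=\theta+\eps\,\partial\phi|_U.$$
The residue of $\theta_\eps$ along $\Delta$ is
$\langle\ell(\lambda),o_\Delta\rangle+\eps\sum_k\varpi_k(v_\Delta)$. By
\eqref{generic} and Lemma~\ref{null}, all these residues are non-zero for small
$\eps>0$.

\begin{prop} \label{no escape}
There is a compact subset of $U$ that contains the zeros in $U$ of $\theta_\eps$
for all sufficiently small $\eps\geq0$.
\end{prop}

\begin{proof}
Otherwise there are $\eps_n\to0$, and zeros $a_n\in U$ of $\theta_{\eps_n}$ that
converge to a boundary point. The section $\theta$ vanishes at this point, so
$o_\Delta=0$ for every component $\Delta$ through it. By Lemma~\ref{null},
$\phi(a_n)\to+\infty$. Define $t_n\in T$ by $\varpi_k(t_n)=\|\kappa_k(a_n)\|$. Since
$\sum\varpi_k$ is a positive combination of simple roots, we may assume that
$\alpha_j(t_n)\to+\infty$ for some $j$.

On the tangent space to $\CN^{st}$ at $a_n$ we have
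\begin{equation} \label{multipliers}
\eta+\eps_n\,\partial\phi=\textstyle\sum_kc_{k,n}\,d\psi_k
\end{equation}
for some scalars $c_{k,n}$. Evaluate this on the vector field generated by
$\zeta\in\ft$. The action of $T$ multiplies $\wt\pi$ and the $\kappa_k$ by constants,
so the left-hand side stays bounded. The right-hand side is
$\pm\sum_kc_{k,n}\alpha_k(\zeta)p_k$. Hence the $c_{k,n}$ are bounded.

The torsors $\pi(a_n)$, with their unitary connections, converge to a pair
$(E,\nabla)$. We may assume that the sections $\varpi_k(t_n)^{-1}\kappa_k(a_n)$
converge to non-zero sections $\kappa_k$. Choose a closed disc that avoids $S$, $Y$
and the zeros of all the $\kappa_k$. On it, choose convergent $N$-frames for the
rescaled sections. In these frames $d\psi_k$ is the form
$\alpha_k(t_n)^{-1}f_k\,dz$.

Let $\xi$ be a smooth $(0,1)$-form supported in the disc, with values in the
nilradical of the $j$-th maximal parabolic. By means of our frames, it defines a
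deformation of the $\bar\partial$-operator, and thus a tangent vector $\xi_n$ to
$\CN$ at $a_n$. We have $d\psi_k(\xi_n)=0$ for $k\neq j$, and $d\psi_j(\xi_n)\to0$.

This deformation changes neither the fibers at $Y$ nor the values of the $\kappa_k$
there. It affects $\phi$ only through the metrics, which are smooth functions on the
space of torsors in $M$ framed at $Y$. The tangent vectors to the latter space
defined by $\xi$ converge. Hence $\partial\phi(\xi_n)$ is bounded.

Now \eqref{multipliers} gives $\eta(\xi_n)\to0$. So the matrix $A$ of $\nabla$ in the
limiting frame satisfies $\int(A,\xi)=0$ for all such $\xi$, that is, it takes values
in the $j$-th maximal parabolic. Therefore $\nabla$ preserves the line spanned by
$\kappa_j$ on the disc, and hence everywhere. This contradicts (B).
\end{proof}

By Proposition~\ref{no escape}, $\theta$ and $\theta_\eps$ have the same Euler number
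on $U$. For small $\eps>0$, the form $\theta_\eps$ is a section of the logarithmic
cotangent bundle of $\ol U$ without zeros on the boundary. Its Euler number is
therefore the degree of the top Chern class of this bundle. By the logarithmic
Gauss--Bonnet formula for orbifolds, and since $U$ has no stabilizers, this degree is
$(-1)^{\dim U}\chi(U)$. This proves part (a).

\ssec{}

We turn to part (b). For a stack $Z$ that is representable and of finite type over
$\CN$, set $\chi(Z)=\chi(Z\times_\CN A)$, with $A$ as in Sect.~\ref{N}. If $Z$ is an
algebraic space, this is the usual Euler characteristic. If $T$ acts on $Z$
compatibly with its action on $\CN$, then all non-zero fibers of $\psi$ are
isomorphic, and we set
$$e(Z)=\chi(Z)-\chi(Z\cap\{\psi=1\}).$$
Thus the direct image under $\psi$ of the constant function $1$ on $Z$ is
$e(Z)\delta_0$ plus a constant.

The invariant $e$ is additive, and it can be computed fiberwise along $T$-invariant
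maps. It is multiplicative on products, when the functions $\psi$ are added. It
vanishes if all fibers of $\psi$ have the same Euler characteristic. Finally, it does
not change if we pass to the fixed points of an action of $\BG_m$ that preserves
$\psi$.

Consider the map $(\psi_1,...,\psi_r):\CN^{st}\to\BC^r$. Its fibers over
$(\BC^\times)^r$ are isomorphic to $U$. Every other fiber is preserved by a
one-parameter subgroup of $T$. This subgroup has no fixed points, because stable
torsors have finite automorphism groups, so such a fiber has Euler characteristic
zero. The hyperplane $\sum y_k=1$ in $(\BC^\times)^r$ has Euler characteristic
$(-1)^{r-1}$. Hence
\begin{equation} \label{e and U}
e(\CN^{st})=(-1)^r\chi(U).
\end{equation}

\ssec{}

For $J\subset\{1,...,r\}$, let $P_J\supset B$ be the intersection of the maximal
parabolics indexed by $J$. Let $R_J(E)$ be the space of reductions of $E$ to $P_J$
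whose degrees, for all $k\in J$, are positive. These degrees are bounded from above
in any family of finite type, so $R_J(E)$ is of finite type, uniformly in such
families. We claim that
\begin{equation} \label{Langlands}
\sum_J(-1)^{|J|}\chi(R_J(E))=
\begin{cases}1&\text{if $E$ is stable},\\0&\text{otherwise.}\end{cases}
\end{equation}

This is the inversion formula of \cite{LR}; let us recall its proof. We may take
$\lambda$ rational. The Levi torsor of a reduction to $P_J$ has a unique
Harder--Narasimhan reduction \cite{Be, TW}. So $R_J(E)$ is stratified by the spaces of
reductions to $P_{J'}$, $J'\supset J$, with a semistable Levi torsor and a given slope
$\gamma$. Here $\gamma$ lies in the center of the Levi subalgebra, the degrees are
$\varpi_k(\gamma)$, and the conditions are
$$\varpi_k(\gamma)>0\ \text{ for }k\in J,\qquad
\alpha_k(\gamma)>0\ \text{ for }k\in J'-J.$$
By Langlands' combinatorial lemma, for fixed $J'\neq\emptyset$ and $\gamma$, the sum of
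$(-1)^{|J|}$ over all $J\subset J'$ satisfying these conditions is zero. The remaining
term, $J'=\emptyset$, gives \eqref{Langlands}.

Let $R_J$ be the stack over $\CN$ with fibers $R_J(\pi(a))$. We stratify it by the
position $w\in W/W_{P_J}$ of the reduction relative to the $N$-structure at the generic
point of $X$, and denote the strata by $R_{J,w}$.

\begin{lem} \label{vanishing}
We have $e(R_{J,w})=0$, unless $P_J=B$ and $w$ is the longest element.
\end{lem}

\begin{proof}
In all other cases the group $N_w=N\cap wP_Jw^{-1}$ contains a simple root subgroup,
say that of $\alpha_k$. A point of $R_{J,w}$ gives a generic reduction of the
$N$-torsor to $N_w$. For $y\in X-S$, let $R^y$ be the open substack where this reduction
is regular at $y$. Finitely many of them cover $R_{J,w}$, so it is enough to treat
$Z=R^y-(R^{y_1}\cup...\cup R^{y_l})$, where the $y_i$ differ from $y$.

Trivialize the $N_w$-torsor on the formal disc at $y$, and reglue it by
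$\exp(ue_k/z)$, $u\in\BC$. This preserves $Z$, since it changes neither the degrees nor
the data away from $y$, and it adds $u$ to $\psi$. This action of $\BG_a$ descends to
the quotient by a subgroup of finite codimension in $N_w[[z]]$ that it normalizes. The
quotient is fibered over $Z$ in affine spaces. Hence all fibers of $\psi$ on $Z$ have the
same Euler characteristic.
\end{proof}

\ssec{}

Let $Z^+$ denote the remaining stratum. By \eqref{e and U}, \eqref{Langlands} and
Lemma~\ref{vanishing},
\begin{equation} \label{unfolded}
\chi(U)=e(Z^+).
\end{equation}
The space $Z^+$ classifies a reduction to $N$ and a reduction to $B^-$ that are
generically transversal. So it is a union of open Zastava spaces in the sense of
\cite{BFGM}, with parabolic structure along $S$.

Let us describe it in local terms. Put $\lambda_x=\lambda_i$ for $x=x_i$, and
$\lambda_x=0$ for $x\notin S$. A generically transversal reduction to $B^-$ is a generic
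trivialization of the $N$-torsor. So a point of $Z^+$ is a collection of cosets
$$n_x\in N((z))/(N((z))\cap I_{\lambda_x}),\qquad x\in X,$$
almost all of them trivial, and $\psi$ is the sum of the local residues. Let
$v_k^*\in V_k^*$ be the lowest vector. For $\gamma\in\ft_\BR$, let $Z_x(\gamma)$ be the
variety of cosets $n$ such that
$$\ord_{\lambda_x}(n^{-1}v_k^*)=\varpi_k(\gamma)\quad\text{for all }k.$$
For $x\notin S$ this is an intersection of two opposite semi-infinite orbits in the
affine Grassmannian, as in \cite{MV}. A collection $n_x\in Z_x(\gamma_x)$ belongs to
$Z^+$ if and only if $(2-2g)\rho+\sum_x\gamma_x$ is positive.

\begin{lem} \label{local}
We have $e(Z_x(\gamma))=\epsilon(w)$ if $\gamma=w\cdot\lambda_x$ for some $w\in W$, and
$e(Z_x(\gamma))=0$ otherwise.
\end{lem}

\begin{proof}
Let $u\in\BG_m$ act by $n(z)\mapsto u^\rho\,n(uz)\,u^{-\rho}$. This action preserves
$Z_x(\gamma)$ and $\psi$. The space of cosets has coordinates indexed by the
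$z^je_\alpha$ with $\alpha\in\Phi^+$ and $j<\alpha(\lambda_x)$, of weight
$j+\alpha(\rho)$. Since $\lambda_x+\rho$ is strictly dominant, the value
$j=-\alpha(\rho)$ is allowed for every $\alpha$. So the fixed locus is a copy of $N$,
consisting of the elements $z^{-\rho}n_0z^\rho$.

If $n_0\in B^-wB^-$, then the highest of the weights that occur in $n_0^{-1}v_k^*$ is
$-w^{-1}\varpi_k$. It follows that $z^{-\rho}n_0z^\rho$ lies in $Z_x(w\cdot\lambda_x)$.
It remains to show that $e(N^w)=\epsilon(w)$, where $N^w=N\cap B^-wB^-$ and $\psi$ is the
sum of the simple root coordinates.

The set $N^1$ is a point, so $e(N^1)=1$. For a simple reflection $s_k$, the union
$N^w\cup N^{ws_k}$ is stable under right multiplication by $\exp(ue_k)$, which adds $u$
to $\psi$. Hence $e(N^w)+e(N^{ws_k})=0$, and we conclude by induction on the length.
\end{proof}

Finally, stratify $Z^+$ by the values $\gamma_{x_i}$ and by the multiset of the non-zero
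values $\gamma_x$, $x\notin S$. Each stratum maps to a space of colored configurations in
$X-S$, and the fibers are products of the $Z_x(\gamma_x)$. The space of configurations
with $n_1,...,n_l$ points of the respective colors has Euler characteristic equal to the
coefficient of $y_1^{n_1}\cdots y_l^{n_l}$ in $(1+y_1+...+y_l)^{\chi(X-S)}$, and
$\chi(X-S)=-s$. By Lemma~\ref{local}, $e(Z^+)$ is therefore the sum of the coefficients
of $e^\gamma$, over all positive $\gamma$, in
$$e^{(2-2g)\rho}\Big(\sum_w\epsilon(w)e^{w\cdot0}\Big)^{-s}\
\prod_{i=1}^m\ \sum_w\epsilon(w)e^{w\cdot\lambda_i}.$$
By Weyl's denominator formula this is the series \eqref{series}. Together with
\eqref{unfolded}, this proves part (b) of Theorem~\ref{Euler}.

\begin{thebibliography}{LWYZ}

\bibitem[BJMR]{BJMR} L.~Battaglia, A.~Jevnikar, A.~Malchiodi and D.~Ruiz,
{\it A general existence result for the Toda system on compact surfaces},
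Adv. Math. {\bf 285} (2015).

\bibitem[Be]{Be} K.~Behrend, {\it Semi-stability of reductive group schemes over
curves}, Math. Ann. {\bf 301} (1995).

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, {\it Opers}, arXiv:math/0501398.

\bibitem[BF]{BF} D.~Ben-Zvi and E.~Frenkel, {\it Geometric realization of the
Segal--Sugawara construction}, London Math. Soc. Lecture Note Ser. {\bf 308} (2004).

\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, {\it Uhlenbeck spaces
via affine Lie algebras}, Progr. Math. {\bf 244} (2006).

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c,
{\it Intersection cohomology of Drinfeld's compactifications}, Selecta Math. {\bf 8} (2002).

\bibitem[BGV]{BGV} A.~Braverman, D.~Gaitsgory and M.~Vybornov, {\it Relation between two
geometrically defined bases in representations of $GL_n$}, arXiv preprint (2004).

\bibitem[CL]{CL} C.-C.~Chen and C.-S.~Lin, {\it Mean field equation of Liouville type with
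singular data: topological degree}, Comm. Pure Appl. Math. {\bf 68} (2015).

\bibitem[ChL]{ChL} Z.~Chen and C.-S.~Lin, {\it On number and evenness of solutions of the
$SU(3)$ Toda system on flat tori with non-critical parameters}, J. Differential Geom. (2023).

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, {\it Non-vanishing of geometric Whittaker
coefficients for reductive groups}, arXiv preprint (2022).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\it Whittaker patterns in the
geometry of moduli spaces of bundles on curves}, Ann. of Math. {\bf 153} (2001).

\bibitem[LR]{LR} G.~Laumon and M.~Rapoport, {\it The Langlands lemma and the Betti numbers
of stacks of $G$-bundles on a curve}, Internat. J. Math. {\bf 7} (1996).

\bibitem[LLWY]{LLWY} Y.~Lee, C.-S.~Lin, J.~Wei and W.~Yang, {\it Degree counting and shadow
system for Toda system of rank two: one bubbling}, J. Differential Equations (2018).

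\bibitem[LWYZ]{LWYZ} C.-S.~Lin, J.~Wei, W.~Yang and L.~Zhang, {\it On rank-2 Toda systems with
arbitrary singularities: local mass and new estimates}, Anal. PDE {\bf 11} (2018).

\bibitem[MS]{MS} V.~Mehta and C.~S.~Seshadri, {\it Moduli of vector bundles on curves with
parabolic structures}, Math. Ann. {\bf 248} (1980).

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, {\it Geometric Langlands duality and
representations of algebraic groups over commutative rings}, Ann. of Math. {\bf 166} (2007).

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, {\it The Whittaker functional is a shifted
microstalk}, arXiv preprint (2022).

\bibitem[Ry]{Ry} L.~Rybnikov, {\it A proof of the Gaudin Bethe Ansatz conjecture},
Int. Math. Res. Not. (2020).

\bibitem[Si]{Si} R.~Silvotti, {\it On a conjecture of Varchenko}, Invent. Math. {\bf 126} (1996).

\bibitem[TW]{TW} C.~Teleman and C.~Woodward, {\it Parabolic bundles, products of conjugacy
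classes, and Gromov--Witten invariants}, Ann. Inst. Fourier {\bf 53} (2003).

\end{thebibliography}

\end{document}
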